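\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\TL}{\tilde O}
\newcommand{\SSK}{\textsc{Sskp}}
\newcommand{\MSK}{\textsc{Mskp}}

\title{Multiple Source $k$ Shortest Simple Paths Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical companion of the replacement path problem is to find the $k$
shortest simple paths from $s$ to $t$. In an undirected graph with positive edge
lengths, (Katoh, Ibaraki and Mine, Networks 1982) do this in $\TL(km)$
time.\footnote{$\TL$ hides factors polylogarithmic in $n$ and $k$.}
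{\em What does it cost to find these paths for every target $t$?} If paths may
repeat vertices, (Eppstein, SICOMP 1998) needs only $\TL(m+kn)$ time. For simple
paths, the best known method handles each target separately and takes
$\TL(kmn)$ time.

We give a deterministic algorithm that takes $\TL(m+k^2n)$ time for one source
and $\TL(\sigma m+k^2\sigma n)$ time for $\sigma$ sources. For every fixed $k$,
the single source problem is therefore solvable in nearly linear time. The
algorithm rests on a data structure that is built once for the source in $\TL(m)$
time. Given any $t$ and $k$, it produces in $\TL(k)$ time a graph with $O(k)$
edges that has the same $k$ shortest simple $s$--$t$ paths. The same structure
finds, in $\TL(m+kn)$ time, a subgraph with at most $k(n-1)$ edges that preserves
the $k$ shortest simple paths to all targets. It also lists the simple paths of
length at most $L$ to any target in time nearly linear in the output. These last
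three bounds are optimal up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

The replacement path problem asks for a shortest path from $s$ to $t$ that avoids
each edge in turn. The cheapest replacement path is the second shortest simple
path, and by repeating this idea one can rank all simple paths by length. This is
the $k$ shortest simple paths problem of Yen \cite{Yen} and Lawler
\cite{Lawler}, also known as the $k$-replacement path problem \cite{GJM}. For a
single pair in an undirected graph, replacement paths take $\TL(m)$ time
\cite{MMG,HS} and the $k$ shortest simple paths take $\TL(km)$ time \cite{KIM}.

For replacement paths, the next step was to go from one target to all targets. In
undirected unweighted graphs, Chechik and Cohen \cite{CC} obtained
$\TL(m\sqrt n+n^2)$ time for one source, and Gupta, Jain and Modi \cite{GJM}
obtained $\TL(m\sqrt{n\sigma}+\sigma n^2)$ time for $\sigma$ sources. Both papers
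give conditional lower bounds showing that combinatorial algorithms cannot avoid
the first term. We take the same step for the ranking problem.

Throughout, $G$ is an undirected graph with $n$ vertices, $m\ge n-1$ edges and
positive real edge lengths. A {\em top-$k$ set} for $(s,t)$ is a set of $k$ simple
$s$--$t$ paths such that no other simple $s$--$t$ path is shorter than the longest
of them. If there are fewer than $k$ such paths, it is the set of all of them.

\medskip\noindent
{\bf Single Source $k$ Shortest Simple Paths Problem} ($\SSK$): {\it Given $G$, a
source $s$ and an integer $k$, find a top-$k$ set for $(s,t)$ for every vertex
$t$.}

\medskip\noindent
{\bf Multiple Source $k$ Shortest Simple Paths Problem} ($\MSK$): {\it Given $G$,
$k$ and a set $\mathcal S$ of $\sigma$ sources, find a top-$k$ set for $(s,t)$ for
every $s\in\mathcal S$ and every vertex $t$.}

\medskip
For each path we must output its length, and a description from which its edges
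can be listed in time linear in their number.

If paths are allowed to repeat vertices, Eppstein \cite{Eppstein} solves the
single source problem in $O(m+n\log n+kn)$ time. For simple paths and $k\ge3$, we
know of no bound better than the $\TL(kmn)$ obtained by running \cite{KIM} once
for each target. We show that all targets can share one pass over the graph.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that solves $\SSK$ in $\TL(m+k^2n)$ time, and
hence $\MSK$ in $\TL(\sigma m+k^2\sigma n)$ time.
\end{theorem}

For polylogarithmic $k$, this saves a factor of almost $n$ and matches the cost of
a shortest path tree up to polylogarithmic factors. So the $m\sqrt n$ barrier for
single source replacement paths has no analogue here, even in weighted graphs.
Theorem \ref{thm:main} follows from a stronger statement.

\begin{theorem}\label{thm:kernel}
Given $G$ and $s$, we can compute in $\TL(m)$ time a shortest path tree $T$ of $s$
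and a data structure with the following property. Given $t$ and $k$, it returns in
$\TL(k)$ time a subgraph $H$ of $G$ such that
\begin{enumerate}
\item every top-$k$ set for $(s,t)$ in $H$ is a top-$k$ set for $(s,t)$ in $G$,
and
\item $H$ consists of a subtree of $T$ and at most $k-1$ other edges.
\end{enumerate}
The subgraph is returned as a multigraph with $O(k)$ edges, in which paths of $T$
are replaced by single edges.
\end{theorem}

We call $H$ a {\em kernel}. The kernel has two further uses.

\begin{theorem}\label{thm:subgraph}
In $\TL(m+kn)$ time we can find a subgraph of $G$ with at most $k(n-1)$ edges that
contains a top-$k$ set for $(s,t)$ for every $t$.
\end{theorem}

\begin{theorem}\label{thm:list}
After $\TL(m)$ preprocessing for $s$, the following query can be answered: given
$t$ and $L$, list all simple $s$--$t$ paths of length at most $L$. The query time
is $\TL(1+N)$, where $N$ is the total number of edges on the listed paths.
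\end{theorem}

Section \ref{sec:lower} discusses tightness. In one respect we fall short of the
ideal: the term $k^2n$ in Theorem \ref{thm:main} is a factor $k$ larger than the
number of lengths to be output. The loss comes only from running \cite{KIM} on the
kernels. Any algorithm that solves the single pair problem on graphs with $O(k)$
edges in time $\tau(k)$ gives $\TL(m+kn)+n\,\tau(k)$ for $\SSK$.

\subsection{Related Work}

In weighted directed graphs, the single pair problem takes $\TL(kmn)$ time
\cite{Yen,Lawler,GL}. In unweighted directed graphs it takes $\TL(km\sqrt n)$ time
\cite{RZ}, which Harada and Terao \cite{HT} recently made $O(km\sqrt n)$ and
deterministic. Bernstein \cite{Bernstein} gave a $(1+\epsilon)$-approximation in
nearly linear time per path.

Less is known for many targets. Agarwal and Ramachandran \cite{AR} solve the all
pairs problem in directed graphs in $\TL(mn)$ time for $k=2$ and in $\TL(mn^2)$
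time for $k=3$. For undirected graphs, Theorem \ref{thm:main} gives $\TL(mn)$ for
every fixed $k$. D'Emidio and Di Stefano \cite{DD} study the single source problem
in directed graphs. Their algorithm is faster in practice than handling the
targets separately, but it has the same worst case bound.

Rizzi, Sacomoto and Sagot \cite{RSS} list the $s$--$t$ paths of bounded length in
an undirected graph in $\TL(m)$ time per path. Birmel\'e et al.\ \cite{Birmele}
achieve time linear in input plus output when there is no bound on the length.
Theorem \ref{thm:subgraph} may be compared with fault tolerant BFS structures,
which can need $\Omega(n^{3/2})$ edges already for one failure \cite{PP}.

Several of our ideas have earlier sources. Shrinking the input to $O(k)$ edges is
how Eppstein \cite{EppsteinMST} speeds up the search for the $k$ smallest spanning
trees. Ranking non-tree edges with a heap is the basis of \cite{Eppstein}. Our
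rule for propagating labels along fundamental cycles is a form of the rule that
Suurballe and Tarjan \cite{ST} use to find shortest pairs of disjoint paths. We
prove the version we need from scratch. The new point is that the rule can be run
for any target in $\TL(k)$ time, without reading the graph.

\section{Previous Approach: Katoh, Ibaraki and Mine \cite{KIM}}

The single pair algorithm divides the paths that it has not yet reported into
classes. A class consists of the paths that start with a given prefix and then
avoid some given edges. After reporting a path, the algorithm splits its class and
finds the best new path in each part. This is a second shortest path computation
in $G$ with the prefix deleted. In an undirected graph it needs one shortest path
tree from each end and one scan of the edges. We use the result as a black box.

\begin{lemma}[\cite{KIM}]\label{lem:kim}
In an undirected graph with $n$ vertices, $m$ edges and nonnegative lengths, a
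top-$k$ set for a given pair can be found in $\TL(k(m+n))$ time.
\end{lemma}

Little of this work can be reused for another target, because both the second
tree and the deleted prefixes depend on $t$. For walks, sharing is easy: a prefix
of one of the $k$ best walks can be taken to be one of the $k$ best walks to its
own end. For simple paths this fails. Take a triangle in which the edges $(s,t)$
and $(t,v)$ have length $1$ and $(s,v)$ has length $10$, and add many paths of
length $2$ between $t$ and $v$. The second shortest simple path to $t$ is $s,v,t$,
but its prefix $s,v$ is the {\em longest} simple path to $v$.

\section{Our Approach}

Fix a shortest path tree $T$ of $s$, let $d(v)$ be the distance from $s$ to $v$,
and call the edges outside $T$ {\em chords}. Undirected graphs have an exchange
property: a path with two new chords can be turned into a path that is no longer
and has only one of them (Lemma \ref{lem:exchange}). So, as we go through the paths
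in order of length, chords can be introduced one at a time, and $k-1$ of them
suffice. The task is to find these chords without looking at the others.

We grow the kernel from the tree path between $s$ and $t$. A new chord brings with
it at most two new paths of $T$, which we call {\em branches}. Each tree edge $e$
of the kernel gets a label $\lambda(e)$, the length of a shortest simple $s$--$t$
path through $e$. For an edge $g=(u,v)$ of length $w(g)$, put
$\ell(g)=d(u)+w(g)+d(v)$. If $e$ lies on the fundamental cycle of a chord $g$, then
$e$ proposes $g$ with the key
\[
  \lambda(e)+\ell(g)-\ell(e).
\]
We show that the proposal with the least key always identifies the next chord.
Since $\ell$ does not depend on $t$, the proposals of a branch can be read in
sorted order from lists prepared in advance.

The obstacle is repetition. The cycle of a chord may meet $\Omega(k)$ branches,
and each of them may propose it. We could then go through $\Omega(k^2)$ proposals
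to collect $k$ chords. We do not try to eliminate repetitions. Instead, each
branch remembers the single edge whose proposal created it, called its
{\em guard}, and ignores the chords whose cycle contains the guard. We prove that
nothing is lost by this (Section \ref{sec:outside}). We also prove that
{\em every} remaining proposal, repeated or not, certifies a different simple path
whose length is at most the key (Section \ref{sec:inside}). So we may stop after
$k-1$ proposals.

\section{Notation}

\begin{itemize}
\item We assume that $G$ is connected, since only the component of $s$ matters.
Parallel edges are allowed.
\item All paths are simple. $|Q|$ is the length of the path $Q$, and $w(g)$ is the
length of the edge $g$.
\item $T$ is a shortest path tree rooted at $s$, with the root at the top, and
$d(v)$ is the distance from $s$ to $v$. A {\em chord} is an edge that is not in
$T$.
\item $T[a,b]$ is the path of $T$ between $a$ and $b$. Every vertex counts as its
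own ancestor. $T_y$ is the set of vertices that have $y$ as an ancestor.
\item A chord $(u,v)$ {\em covers} the edges of $T[u,v]$. So it covers the tree
edge with lower end $y$ if and only if exactly one of $u,v$ lies in $T_y$.
\item For any edge $g=(u,v)$, $\ell(g)=d(u)+w(g)+d(v)$. For a tree edge $e$ with
lower end $y$, this is $\ell(e)=2d(y)$.
\item Until Section \ref{sec:general}, $t\ne s$ is the target of the current
query.
\end{itemize}

\section{Preliminaries}

\begin{observation}\label{obs:ell}
If a chord $g$ covers $e$, then $\ell(g)\ge\ell(e)$.
\end{observation}

Indeed, let $y$ be the lower end of $e$ and let $g=(u,v)$ with $v\in T_y$. Then
$d(u)+w(g)\ge d(v)\ge d(y)$.

\begin{definition}
A subgraph $H$ is {\em closed} if it consists of a subtree of $T$ that contains
$s$ and $t$, together with some chords that have both ends in this subtree. The
{\em foot} of a vertex is its lowest ancestor in $H$.
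\end{definition}

If $H$ is closed, then $H\cup T$ is $H$ with trees hanging from its vertices. This
gives the following facts.

\begin{observation}\label{obs:foot}
Let $H$ be closed.
\begin{enumerate}
\item[(a)] A path in $H\cup T$ from a vertex $u$ to a vertex of $H$ starts by
climbing from $u$ to its foot, and it stays in $H$ afterwards.
\item[(b)] Let $(p,q)$ be a chord, and let $a$ and $b$ be the feet of $p$ and $q$.
If $a=b$, the chord covers no edge of $H$. Otherwise $T[p,q]$ is the concatenation
of $T[p,a]$, $T[a,b]$ and $T[b,q]$, and the edges of $H$ that the chord covers are
those of $T[a,b]$.
\end{enumerate}
\end{observation}

\begin{lemma}\label{lem:exchange}
Let $H$ be closed and let $Q$ be an $s$--$t$ path that is not contained in $H$.
Then some $s$--$t$ path of length at most $|Q|$ has exactly one chord outside $H$.
\end{lemma}
\begin{proof}
By Observation \ref{obs:foot}(a), $Q$ has a chord outside $H$. Suppose it has two,
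$g_1$ and $g_2$. Removing them splits $Q$ into a first part containing $s$, a
middle part $M$, and a last part. Walk up $T$ from a vertex of $M$. Let $z$ be the
first vertex of the first or the last part that we meet; it exists because the
walk ends at $s$. Let $y$ be the last vertex of $M$ that we meet before $z$.

The path $T[y,z]$ is a shortest path, it has no chords, and none of its inner
vertices is on $Q$. Replace the part of $Q$ between $y$ and $z$ by $T[y,z]$. As
$G$ is undirected, this is possible whichever of $y$ and $z$ comes first on $Q$.
The result is an $s$--$t$ path that is no longer than $Q$, has no new chord, and
contains exactly one of $g_1$ and $g_2$. Repeat until one chord outside $H$ is
left.
\end{proof}

To reason about paths through a given edge, we remove that edge and let the two
loose ends move.

\begin{definition}
For $a\ne b$, an {\em $(a,b)$-linkage} is a pair of vertex disjoint paths, one
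starting at $s$ and one starting at $t$, that end at $a$ and $b$ in either order.
A path may consist of a single vertex. The {\em cost} of the linkage is its total
length minus $d(a)+d(b)$.
\end{definition}

\begin{observation}\label{obs:link}
Let $g=(a,b)$ be an edge. Deleting $g$ is a bijection from the $s$--$t$ paths
through $g$ to the $(a,b)$-linkages. The length of the path equals the cost of the
linkage plus $\ell(g)$.
\end{observation}

We use three operations on a linkage. None of them increases the cost.
\begin{itemize}
\item {\bf Cut at $z$.} Here $z$ lies on one of the two paths, say the one that
ends at $a$. We shorten this path so that it ends at $z$. The removed part has
length at least $d(a)-d(z)$.
\item {\bf Extend to $y$.} Here $y$ is not on the linkage and is a child of one of
its ends, say $a$. We append the tree edge $(a,y)$, whose length is $d(y)-d(a)$.
\item {\bf Move to $x$.} Here $x$ is any vertex. Let $z$ be the lowest ancestor of
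$x$ on the linkage, which exists because $s$ is on the linkage. We cut at $z$ and
extend along $T[z,x]$ down to $x$. This replaces one of the two ends by $x$,
though we cannot choose which.
\end{itemize}

The next two lemmas say that the cheapest $(a,b)$-linkage costs exactly as much as
the cheapest linkage for the two ends of an edge of $T[a,b]$.

\begin{lemma}\label{lem:collapse}
Given an $(a,b)$-linkage, there is an edge $(x,y)$ of $T[a,b]$ and an
$(x,y)$-linkage of no larger cost.
\end{lemma}
\begin{proof}
While the tree path between the two ends has an inner vertex, move to such a
vertex. Whichever end is replaced, the tree path between the ends shrinks to a
proper subpath.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $(x,y)$ be a tree edge with lower end $y$, and let $\Lambda$ be an
$(x,y)$-linkage. Let $u\notin T_y$ and $v\in T_y$. Then
$\Lambda\cup T[s,u]\cup T[s,v]$ contains a $(u,v)$-linkage whose cost is at most
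that of $\Lambda$.
\end{lemma}
\begin{proof}
First let $v=y$. Move to $u$. If this replaces the end $x$, we are done. Otherwise
the path that ended at $y$ was cut at an ancestor of $u$ and extended to $u$. As
$y$ is not an ancestor of $u$, the vertex $y$ is no longer on the linkage. Extend
the end $x$ to $y$. This gives a $(u,y)$-linkage.

For general $v$, we now push the end $y$ down to $v$ one edge at a time. Suppose
we have a $(u,z)$-linkage, where $z\ne v$ lies on $T[y,v]$, and let $z'$ be the
child of $z$ on $T[y,v]$. There are three cases.
\begin{enumerate}
\item $z'$ is not on the linkage. Extend the end $z$ to $z'$.
\item $z'$ is on the path that ends at $z$. Cut at $z'$.
\item $z'$ is on the path that ends at $u$. Cutting at $z'$ gives a
$(z,z')$-linkage. Since $u\notin T_{z'}$, we can apply the first paragraph to the
tree edge $(z,z')$.
\end{enumerate}
In each case we obtain a $(u,z')$-linkage of no larger cost. All edges that we add
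lie on $T[s,u]$ or $T[s,v]$.
\end{proof}

\section{Growing the Kernel}\label{sec:grow}

The algorithm maintains a closed subgraph $H$. The tree edges of $H$ are
partitioned into {\em branches}. A branch is a path $T[a,p]$ with at least one
edge, where $a$ is an ancestor of $p$. Each branch has a {\em label}. The first
branch is $T[s,t]$. Every other branch also has a {\em creator}, which is a chord,
and a {\em guard}, which is a tree edge. For an edge $e$ of a branch, $\lambda(e)$
is the label of that branch, and
\[
  \nu(e)=\lambda(e)-\ell(e).
\]

\begin{definition}\label{def:cand}
A {\em candidate} of a branch $B$ is a pair $(g,e)$ such that the chord $g$ covers
some edge of $B$, $g$ does not cover the guard of $B$ (if $B$ has one), and $e$ is
the lowest edge of $B$ that $g$ covers. Its {\em key} is $\nu(e)+\ell(g)$.
\end{definition}

Algorithm \ref{alg:kernel} keeps the candidates in a priority queue. For now we
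think of all candidates of a branch as being inserted at once. Section
\ref{sec:ds} shows how to do this implicitly.

\begin{algorithm}[ht]
\DontPrintSemicolon
$H\leftarrow T[s,t]$, a branch with label $d(t)$\;
insert the candidates of this branch into the queue\;
\While{the queue is not empty and fewer than $k-1$ candidates were extracted}{
  extract a candidate $(g,e)$ with the least key $\kappa$\;
  \If{$g$ is not in $H$}{
    \ForEach{end $p$ of $g$ that is not in $H$}{
      let $a$ be the foot of $p$\;
      add $T[a,p]$ to $H$ as a branch with label $\kappa$, creator $g$ and guard $e$\;
      insert the candidates of this branch into the queue\;
    }
    add $g$ to $H$\;
  }
}
\Return $H$\;
\caption{Algorithm for finding the kernel of $t$ and $k$}
\label{alg:kernel}
\end{algorithm}

We call one iteration of the while loop a {\em step}. An extraction counts towards
the limit $k-1$ even if its chord is already in $H$.

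\begin{lemma}\label{lem:basic}
Suppose a step extracts $(c,e^*)$ with key $\kappa$ and adds the chord $c=(p,q)$
to $H$. Let $H^-$ be the subgraph before this step, and let $a$ and $b$ be the feet
of $p$ and $q$ in $H^-$.
\begin{enumerate}
\item[(a)] $a\ne b$, and $e^*$ lies on $T[a,b]$. The new edges form one path from
$a$ to $b$, whose inner vertices are new.
\item[(b)] If $y\neq a$ is a vertex of $T[a,p]$, then $T_y$ contains neither $q$
nor any vertex of $H^-$. The same holds with the roles of $(a,p)$ and $(b,q)$
exchanged.
\item[(c)] Every new tree edge $e$ satisfies $\nu(e)\ge\nu(e^*)$.
\item[(d)] Every new candidate has key at least $\kappa$.
\end{enumerate}
Consequently, the extracted keys are nondecreasing and are at least $d(t)$.
\end{lemma}
\begin{proof}
The chord $c$ covers the edge $e^*$ of $H^-$, so (a) follows from Observation
\ref{obs:foot}(b). For (b), $y$ is not in $H^-$, and $H^-$ contains all ancestors
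of its vertices. So $T_y$ has no vertex of $H^-$, and all vertices of $T_y$ have
foot $a$, whereas $q$ has foot $b$.

The chord $c$ covers every new tree edge $e$. By Observation \ref{obs:ell},
$\nu(e)=\kappa-\ell(e)\ge\kappa-\ell(c)=\nu(e^*)$, which is (c). A new candidate
$(g,e)$ has key $\kappa+\ell(g)-\ell(e)\ge\kappa$, again by Observation
\ref{obs:ell}, which is (d). The same computation shows that the candidates of the
first branch have key at least $d(t)$.
\end{proof}

\section{Paths Outside the Kernel}\label{sec:outside}

We first show that the algorithm misses no short path.

\begin{lemma}\label{lem:outside}
Before each step, and after the last one, every $s$--$t$ path that is not contained
in $H$ has length at least the least key in the queue. If the queue is empty, there
is no such path.
\end{lemma}
\begin{proof}
We use induction on the number of steps done. We first note that
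\begin{equation}\label{eq:label}
\text{every $s$--$t$ path through a tree edge $e$ of $H$ has length at least
$\lambda(e)$.}
\end{equation}
This is clear for the first branch. If $e$ was added in a later step, then before
that step the path was not contained in $H$, and $\lambda(e)$ was the least key.
So (\ref{eq:label}) follows from the induction hypothesis. By Observation
\ref{obs:link}, every linkage for the two ends of $e$ has cost at least $\nu(e)$.

Now let $Q$ be an $s$--$t$ path that is not contained in $H$. We must find a
candidate in the queue with key at most $|Q|$. By Lemma \ref{lem:exchange}, we may
assume that $Q$ has exactly one chord $g=(u,v)$ outside $H$. Deleting $g$ from $Q$
gives a $(u,v)$-linkage in $H\cup T$ of cost $|Q|-\ell(g)$.

Let $a$ and $b$ be the feet of $u$ and $v$. By Observation \ref{obs:foot}(a), one
path of the linkage contains $a$ and the other contains $b$. So $a\ne b$, and
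cutting at $a$ and at $b$ gives an $(a,b)$-linkage. By Lemma \ref{lem:collapse},
some edge $e'$ of $T[a,b]$ satisfies
\[
  \nu(e')\le|Q|-\ell(g).
\]
By Observation \ref{obs:foot}(b), $e'$ is an edge of $H$ covered by $g$.

Among all edges of $H$ covered by $g$, let $e$ be one with the least value of
$\nu$, breaking ties in favor of the edge that was added first. Let $B$ be its
branch. We check that $(g,e)$ is a candidate of $B$.
\begin{enumerate}
\item The value $\nu$ strictly decreases as we go down $B$, because $\lambda$ is
constant on $B$ and $\ell$ increases. So $e$ is the lowest edge of $B$ that $g$
covers.
\item If $B$ has a guard $e^*$, then $e^*$ was added before $e$, and
$\nu(e^*)\le\nu(e)$ by Lemma \ref{lem:basic}(c). By the choice of $e$, the chord
$g$ does not cover $e^*$.
\end{enumerate}
This candidate has not been extracted, since $g$ is not in $H$. Its key is
$\nu(e)+\ell(g)\le\nu(e')+\ell(g)\le|Q|$.
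\end{proof}

\section{Paths Inside the Kernel}\label{sec:inside}

We now show that each step certifies one more path of the kernel. This is where
the guards are needed.

\begin{lemma}\label{lem:witness}
Suppose a step extracts a candidate $(g,e)$ of a branch $B$ with key $\kappa$.
After this step, $H$ contains an $s$--$t$ path of length at most $\kappa$, called
the {\em witness} of the step, with the following property.
\begin{enumerate}
\item If $B$ is the first branch, then $g$ is the only chord of the witness.
\item Otherwise, let $c$ be the creator of $B$. The witness contains both $c$ and
$g$. The chord $g$ was added to $H$ after $c$, and all other chords of the witness
were added before $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the steps. Let $y$ be the lower end of $e$, and write
$g=(u,v)$ with $v\in T_y$ and $u\notin T_y$. After the step, $H$ contains $g$,
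$T[s,u]$ and $T[s,v]$.

Suppose first that $B=T[s,t]$. Then $t\in T_y$. Take $T[s,u]$, then $g$, then
$T[v,t]$. The first part avoids $T_y$ and the last part lies in $T_y$, so this is
a path. Its length is at most
\[
  d(u)+w(g)+d(v)+d(t)-2d(y)=\nu(e)+\ell(g)=\kappa .
\]

Now suppose that $B$ has creator $c=(p,q)$ and guard $e^*$, where $p$ is the lowest
vertex of $B$. Let $H^-$ be the subgraph just before $c$ was added. By Lemma
\ref{lem:basic}(b), $T_y$ contains $p$ and $v$, but it contains neither $q$ nor any
vertex of $H^-$.

\medskip\noindent{\bf A linkage at the guard:}
We claim that $H^-$ contains an $s$--$t$ path through $e^*$ of length at most
$\lambda(e^*)$. If $e^*$ is on the first branch, take $T[s,t]$. Otherwise take the
witness of the step that added $e^*$. It has length at most $\lambda(e^*)$, it
lies in the subgraph as it was right after that step, and it contains the chord
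added in that step. By Lemma \ref{lem:basic}(a), it must then contain all edges
added in that step, including $e^*$. This proves the claim. By Observation
\ref{obs:link}, $H^-$ contains a linkage for the ends of $e^*$ of cost at most
$\nu(e^*)$.

\medskip\noindent{\bf Moving the linkage to $u$ and $q$:}
Deleting $e^*$ splits $T$ into two sides. Since $e^*$ is an edge of $H^-$, all of
$T_y$ is on one side, and so $p$ and $v$ are on the same side. The chord $g$ does
not cover $e^*$, so $u$ is on this side too. The chord $c$ covers $e^*$, so $q$ is
on the other side. Hence Lemma \ref{lem:spread} gives a linkage with ends $u$ and
$q$, of cost at most $\nu(e^*)$, inside $H^-\cup T[s,u]\cup T[s,q]$. This linkage
has no vertex in $T_y$.

\medskip\noindent{\bf Closing the linkage:}
Join $u$ to $q$ by the chord $g$, the path $T[v,p]$ and the chord $c$. The path
$T[v,p]$ lies in $T_y$, so the result is an $s$--$t$ path, and it is contained in
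$H$. Its length is at most
\begin{align*}
 &\bigl(\nu(e^*)+d(u)+d(q)\bigr)+w(g)+\bigl(d(v)+d(p)-2d(y)\bigr)+w(c)\\
 &\qquad=\bigl(\nu(e^*)+\ell(c)\bigr)-\ell(e)+\ell(g)
  =\lambda(e)-\ell(e)+\ell(g)=\kappa .
\end{align*}
Its chords are $g$, $c$ and some chords of $H^-$. The chord $g$ is not in $H^-$,
because its end $v$ is not. It differs from $c$, because only $c$ covers $e^*$. So
$g$ was added after $c$.
\end{proof}

\begin{lemma}\label{lem:distinct}
The witnesses of different steps are different, and none of them is $T[s,t]$.
\end{lemma}
\begin{proof}
Every witness has a chord, so it is not $T[s,t]$. No candidate is extracted twice,
so it is enough to recover the candidate from its witness. A chord and a branch
determine at most one candidate. If the witness has a single chord $g$, then its
candidate is the one of the first branch with chord $g$.

Otherwise, by Lemma \ref{lem:witness}, the witness determines $g$ and $c$: they are
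its two chords that were added last, in the order $c,g$. It remains to see that
$g$ cannot give candidates of two branches created by $c$. Use the notation of
Lemma \ref{lem:basic}. If $g$ covered an edge of $T[a,p]$ and an edge of $T[b,q]$,
it would cover the whole tree path between these edges. That path contains
$T[a,b]$, and hence the guard of both branches. This contradicts Definition
\ref{def:cand}.
\end{proof}

\begin{lemma}\label{lem:correct}
The subgraph $H$ returned by Algorithm \ref{alg:kernel} has at most $k-1$ chords,
and every top-$k$ set for $(s,t)$ in $H$ is a top-$k$ set in $G$.
\end{lemma}
\begin{proof}
Each step adds at most one chord. If the queue is empty at the end, then $H$
contains all $s$--$t$ paths by Lemma \ref{lem:outside}. Otherwise there were $k-1$
steps. Let $\kappa$ be the last extracted key, or $d(t)$ if $k=1$. By Lemmas
\ref{lem:basic}, \ref{lem:witness} and \ref{lem:distinct}, $H$ contains $k$
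different $s$--$t$ paths of length at most $\kappa$. All keys left in the queue are
at least $\kappa$. So by Lemma \ref{lem:outside}, every path not contained in $H$
has length at least $\kappa$.
\end{proof}

\section{Finding the Candidates}\label{sec:ds}

It remains to run Algorithm \ref{alg:kernel} in $\TL(k)$ time. We combine heavy
paths \cite{SleatorTarjan} with range trees \cite{Bentley}. The data structure
depends on neither $t$ nor $k$.

\medskip\noindent{\bf Construction of the data structure:}
Compute $T$ and $d$ by Dijkstra's algorithm. For each inner vertex of $T$, call one
child with the largest subtree {\em heavy}. The edges to heavy children partition
the vertices into {\em heavy paths}, and each path $T[s,v]$ meets $O(\log n)$ of
them. Number the vertices in preorder, visiting the heavy child first, and identify
each vertex with its number. Then every set $T_y$ is an interval, and so is every
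subpath of a heavy path.

We build two collections $\mathcal A$ and $\mathcal B$ of weighted points. For
every chord $g$ and each of the two ways of writing it as $(v,u)$, we do the
following.
\begin{enumerate}
\item Add the point $(v,u)$ to $\mathcal A$, with weight $\ell(g)$.
\item For each heavy path that meets $T[s,v]$, let $y$ be its lowest vertex on
$T[s,v]$. If $u\notin T_y$, add the point $(y,u)$ to $\mathcal B$, with weight
$\ell(g)-2d(y)$.
\end{enumerate}
Each point remembers its chord. For each collection and each pair $I,J$ of dyadic
intervals, we store the points in $I\times J$ as a list sorted by weight. Only the
nonempty lists are kept, in a search tree. Any rectangle is then a disjoint union
of $O(\log^2n)$ such products.

\medskip\noindent{\bf Size and construction time:}
There are $O(m\log n)$ points, and each lies in $O(\log^2n)$ lists. So the
structure has size $\TL(m)$ and is built in $\TL(m)$ time.

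\begin{lemma}\label{lem:lists}
Given a branch with its label and guard, we can find in $\TL(1)$ time $O(\log^3n)$
stored lists whose entries correspond bijectively to the candidates of the branch.
Within each list, the key of a candidate is the weight of its entry plus a known
offset.
\end{lemma}
\begin{proof}
Let the branch be $B=T[a,p]$, with label $\lambda$, and let $Y$ be the set of its
vertices other than $a$. Let $U$ be the set of vertices on the same side of the
guard as $p$, or the set of all vertices if there is no guard. Then $U$ is a union
of at most two intervals. By Lemma \ref{lem:basic}(b), $T_y\subseteq U$ for all
$y\in Y$.

Let $e$ be the edge of $B$ with lower end $y$. By Definition \ref{def:cand},
$(g,e)$ is a candidate if and only if $g$ can be written as $(v,u)$ such that
\begin{equation}\label{eq:cand}
\text{$y$ is the lowest ancestor of $v$ on $B$,\quad and\quad
$u\in U\setminus T_y$.}
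\end{equation}
This way of writing $g$ is unique, and the key is $\lambda+\ell(g)-2d(y)$.

Split $Y$ into its $O(\log n)$ intersections with heavy paths. Consider one such
part $Y'$, and let $y_0$ be its lowest vertex.
\begin{enumerate}
\item Suppose $y\in Y'$ and $y\ne y_0$. The next vertex of $B$ is the heavy child
of $y$. So $y$ is the lowest ancestor of $v$ on $B$ exactly when it is the lowest
ancestor of $v$ on its heavy path. Hence the candidates for all these $y$
correspond to the points of $\mathcal B$ in $(Y'\setminus\{y_0\})\times U$. The
offset is $\lambda$.
\item Suppose $y=y_0$. Let $X=T_{y_0}\setminus T_{y'}$ if $y_0$ has a child $y'$ on
$B$, and let $X=T_{y_0}$ otherwise. By (\ref{eq:cand}), the candidates correspond
to the points of $\mathcal A$ in $X\times(U\setminus T_{y_0})$. The offset is
$\lambda-2d(y_0)$.
\end{enumerate}
Each of these regions is a disjoint union of $O(1)$ rectangles. This gives
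$O(\log n)$ rectangles in all, and hence $O(\log^3n)$ lists.
\end{proof}

\noindent{\bf Time taken to run Algorithm \ref{alg:kernel}:}
For each list of each branch, we keep only its first unread entry in a binary heap.
When an entry is extracted, we insert the next entry of the same list. The least
key in the heap is then the least key among all candidates not yet extracted. A
step creates at most two branches, so it causes $\TL(1)$ heap operations.

To find feet, note that $H$ meets each heavy path in a top segment. We record the
lowest vertex of every nonempty segment. Finding a foot, or adding a branch, then
touches $O(\log n)$ heavy paths. We also mark the chords of $H$. All records and
marks are erased after the query. So each step takes $\TL(1)$ time.

\medskip\noindent{\bf Time taken to compress the kernel:}
Let $Z$ consist of the two ends of every branch and every chord of $H$. Then
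$|Z|=O(k)$, the set $Z$ contains $s$ and $t$, and every other vertex of $H$ has
degree two and lies inside a branch. Sort $Z$ in preorder. With one stack scan,
join each $z\in Z\setminus\{s\}$ to its lowest proper ancestor $z'\in Z$ by an edge
of length $d(z)-d(z')$ that stands for $T[z',z]$. Then add the chords of $H$. This
takes $\TL(k)$ time. The result is a multigraph with $O(k)$ edges, whose $s$--$t$
paths correspond bijectively to those of $H$ and have the same lengths.

\medskip
Together with Lemma \ref{lem:correct}, this proves Theorem \ref{thm:kernel}. (If
$t=s$, the kernel is the single vertex $s$.)

\section{Generalizing to All Targets and Multiple Sources}\label{sec:general}

\subsection{Finding the $k$ shortest simple paths}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a source $s$, build the structure of Theorem \ref{thm:kernel} in $\TL(m)$ time.
For each target $t$, compute the compressed kernel, subdivide its parallel edges,
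and apply Lemma \ref{lem:kim}. The kernel has $O(k)$ vertices and edges, so this
takes $\TL(k^2)$ time. Each path is obtained as a sequence of chords and of tree
paths between a vertex and one of its ancestors. Following parent pointers lists
its edges in time linear in their number. The total time is $\TL(m+k^2n)$ per
source.
\end{proof}

\subsection{Finding a sparse subgraph}

\begin{proof}[Proof of Theorem \ref{thm:subgraph}]
Compute the kernels of the $n-1$ targets $t\ne s$, and output $T$ together with all
their chords. This takes $\TL(m+kn)$ time. The output contains every kernel, and it
has at most $(n-1)+(k-1)(n-1)=k(n-1)$ edges.
\end{proof}

\subsection{Listing all paths up to a given length}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Suppose that exactly $K\ge1$ paths from $s$ to $t$ have length at most $L$. Run
Algorithm \ref{alg:kernel} with a different stopping rule: continue as long as the
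queue has a key that is at most $L$. By Lemmas \ref{lem:witness} and
\ref{lem:distinct}, there are at most $K-1$ steps. By Lemma \ref{lem:outside}, the
final subgraph contains all $K$ paths. So in $\TL(K)$ time we obtain a compressed
kernel with $O(K)$ edges that contains them.

We list the paths recursively. A call receives a graph that has been preprocessed
for $s$, a target $t$ and a bound $L$. If the distance from $s$ to $t$ exceeds $L$,
the call returns at once. Otherwise, if $t=s$, it reports the path formed by the
edges chosen on the recursion stack. In the remaining case it computes the
compressed kernel $H$ as above and preprocesses $H-t$ for $s$. Then, for each edge
$g=(u,t)$ of $H$, it chooses $g$ and calls itself on $H-t$ with target $u$ and
bound $L-w(g)$. Every path has exactly one last edge, so every path is reported
exactly once.

A call that leads to $K\ge1$ reported paths takes $\TL(K)$ time. This includes the
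preprocessing of $H-t$ and the child calls that return at once. We charge $\TL(1)$
to each of the $K$ paths. Each chosen edge stands for at least one edge of $G$, so
a path with $h$ edges is charged by at most $h+1$ calls.

Finally, we must expand the chosen edges into edges of $G$. An edge of a kernel
stands for a path in the graph from which the kernel was made. If that path is a
single edge, we copy the description of that edge. Otherwise we store the two ends
of the path, which is a tree path with at least two edges. Every recursive
expansion then has at least two parts, so reporting a path with $h$ edges takes
$O(h+1)$ time. The total time is $\TL(1+N)$.
\end{proof}

\section{Conditional Lower Bounds}\label{sec:lower}

The bounds in this section are standard or known. We include them to show how much
room is left.

Some limits are unconditional. Join $s$ to $k$ middle vertices, and join each
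middle vertex to each of the other $n-k-1$ vertices, using unit lengths. Each of
these other vertices has exactly $k$ paths of length $2$ from $s$, and no shorter
path. So its kernel needs $\Omega(k)$ edges, and the subgraph of Theorem
\ref{thm:subgraph} needs $k(n-k-1)$ edges.

Next, let $k\le n$, and take a chain of $\lceil\log_2k\rceil$ four-cycles followed
by a long path. Writing out the edges of all top-$k$ sets takes $\Omega(kn^2)$
time. For $k\le n$, Theorem \ref{thm:main} does this in $\TL(m+kn^2)$ time, so it
is optimal in the worst case when the paths must be written out.

For the term $\sigma m$ we use the assumption on Boolean matrix multiplication from
\cite{CC,GJM}.

\begin{conjecture}\label{conj:bmm}
A combinatorial algorithm needs $(mn)^{1-o(1)}$ time to multiply two $n\times n$
Boolean matrices that have $m$ nonzero entries in total.
\end{conjecture}

\begin{theorem}
Suppose a combinatorial algorithm solves $\MSK$ with $\sigma$ sources and $k=1$ in
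unweighted graphs in time $\tau(n,m)$. Then two $n\times n$ Boolean matrices with
$m$ nonzero entries can be multiplied combinatorially in
$O(\lceil n/\sigma\rceil\,\tau(3n,m))$ time.
\end{theorem}
\begin{proof}
Let the matrices be $A$ and $B$. Create vertices $a_i,b_i,c_i$ for $1\le i\le n$.
Join $a_i$ to $b_j$ if $A_{ij}=1$, and join $b_j$ to $c_l$ if $B_{jl}=1$. The
distance from $a_i$ to $c_l$ is $2$ exactly when $(AB)_{il}=1$. Use the vertices
$a_i$ as sources, $\sigma$ at a time.
\end{proof}

Under Conjecture \ref{conj:bmm}, Theorem \ref{thm:main} is therefore optimal among
combinatorial algorithms, up to a factor $n^{o(1)}$, whenever $k\le\sqrt{m/n}$.

The restriction to undirected graphs also appears to be necessary. Vassilevska
Williams and Williams \cite{VW} showed that, in weighted directed graphs, finding
the second shortest simple path for a single pair is subcubic equivalent to all
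pairs shortest paths. They also showed that, in unweighted directed graphs, a
combinatorial $O(mn^{1/2-\epsilon})$ algorithm for it would give a truly subcubic
combinatorial algorithm for Boolean matrix multiplication.

\end{document}
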